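# Smirnov's form factor axioms from locality in theories with bound states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the axioms of the form factor bootstrap, including the residue formula for bound states, follow from locality. Consider a massive local quantum field theory in two dimensions in which two lightest particles scatter elastically, with a continuous amplitude. We show that the scattering of any number of lightest particles and their two-body bound states factorizes, and that the Yang–Baxter and fusion equations hold. The form factors of every local operator are meromorphic and satisfy Smirnov's axioms. We assume no analyticity, no higher conserved charges and no asymptotic completeness.

**Contents.** 1. Introduction. 2. The setting and the main theorem. 3. Crossing of one particle. 4. Products of one-particle vectors. 5. Induction on the number of particles. 6. Residues and bound states. 7. Proofs of the analytic estimates.

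## 1 Introduction

The aim of this paper is to derive the axioms of the form factor bootstrap from the principles of local quantum field theory, for models whose $S$-matrix may have bound state poles.

The bootstrap replaces the search for local operators by a system of equations for their matrix elements [KW, Sm]. For the $SU(N)$ invariant Thirring model, for instance, Takeyama [Ta] solves the difference equations by hypergeometric integrals and turns the residue conditions into recurrence relations. Such computations can describe all local operators only if the equations are necessary conditions. In particular, matrix elements given for real rapidities must be values of one meromorphic function.

Let us write down the equations. The form factor $F_n(\theta_1,\dots,\theta_n)$ is a linear form on $\mathcal K^{\otimes n}$, where $\mathcal K$ is the space of particle species.

$$F_n(\dots,\theta_j,\theta_{j+1},\dots)\,S_j(\theta_j-\theta_{j+1})=F_n(\dots,\theta_{j+1},\theta_j,\dots),\tag{I}$$

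$$F_n(\theta_1-2\pi i,\theta_2,\dots,\theta_n)\,v_1\otimes\dots\otimes v_n=F_n(\theta_2,\dots,\theta_n,\theta_1)\,v_2\otimes\dots\otimes v_n\otimes\omega^{-1}v_1,\tag{II}$$

$$2\pi i\operatorname*{res}_{\theta_2=\theta_1+\pi i}F_n=F_{n-2}(\theta_3,\dots,\theta_n)\bigl[\varepsilon_{1n}\,\omega_n\,S_{n-1}(\theta_n-\theta_2)\cdots S_2(\theta_3-\theta_2)-\varepsilon_{12}\bigr],\tag{III}$$

$$-2\pi i\operatorname*{res}_{\theta_2=\theta_1+2iu_b}F_n=F_{n-1}(\theta_1+iu_b,\theta_3,\dots,\theta_n)\,(\Gamma_b\otimes1).\tag{IV}$$

Here $S_j$ is the two-particle $S$-matrix, with the permutation included, acting on the factors $j,j+1$. The map $\varepsilon_{ij}$ contracts two factors. The matrix $\omega$ is the index of mutual locality of the operator, and $\Gamma_b$ fuses two lightest particles into a bound state. Equations (I) and (II) together give the quantum Knizhnik–Zamolodchikov equation.

We recall earlier work on their derivation. Babujian, Fring, Karowski and Zapletal [BFKZ] obtain them from the LSZ formalism and a postulate of maximal analyticity. Niedermaier [N] and Schroer [Sc] connected (II) with the KMS property of wedge algebras. Bostelmann and Cadamuro [BC] proved (I)–(III) in Lechner's models [L], which are built from the Zamolodchikov–Faddeev algebra of a scalar $S$-matrix without poles in the physical strip. For $S$-matrices with poles, Cadamuro and Tanimoto [CT] constructed weakly commuting wedge-local fields and conjectured an extension of the results of [BC]. Factorization itself has been deduced from higher conserved charges [P], or from macrocausality and conservation of the individual momenta in all processes [I].

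Our hypothesis on scattering concerns only two lightest particles. The result is Theorem 2.1.

The proof starts from the polarization-free generators of [BBS]. These are unbounded operators, localized in a wedge, which create one-particle vectors. When there are bound states, their products are not available as Hilbert space operators. We multiply the one-particle vectors in Haagerup's $L^p$ spaces instead, where all products exist.

Associativity of this product gives the crossing relations for $n$ particles from those for fewer particles, except when the bra or the ket is the vacuum. For $n\ge3$ the missing cases lie in the convex hull of the others, so the tube theorem produces a meromorphic function. We identify it with the true form factor when one particle is very fast, and then everywhere by unique continuation. Bound states are added by taking residues.

We do not construct models, and we do not address the sufficiency of the axioms. Stable particles of mass at least twice the lowest mass are not treated as asymptotic states. In the $SU(N)$ invariant Thirring model these are the ranks $3\le l\le N-3$, which occur for $N\ge6$.

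The paper is organized as follows. Section 2 contains the assumptions and the theorem. Section 3 states the crossing property of a single particle. Section 4 introduces the product and treats two particles, and Section 5 carries out the induction. Section 6 gives the residue formulae and completes the proof. The proofs of two analytic statements are postponed to Section 7.

## 2 The setting and the main theorem

### 2.1 Assumptions

Write $k\cdot x=k_+x^++k_-x^-$ with $k_\pm=k^0\pm k^1$. Then $k^2=k_+k_-$, and the right wedge is $W=\{x^+<0<x^-\}$. In these coordinates put $p(\theta)=(e^\theta,e^{-\theta})$.

Let $\mathcal M$ be a von Neumann algebra on a separable Hilbert space $\mathcal H$, and let $U(x)=e^{iP\cdot x}$ be the translations. We write $A(x)=U(x)AU(x)^*$.

**(A1)** The spectrum of $P$ lies in the closed forward cone. There is an invariant unit vector $\Omega$, cyclic and separating for $\mathcal M$. For $x\in\overline W$ we have $\mathcal M(x)\subset\mathcal M$.

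**(A2)** The kernel of $P^2$ is $\mathbb C\Omega$. The mass spectrum in $(0,2)$ consists of eigenvalues $1=m_1<\dots<m_r$, each with finitely many species.

An *internal symmetry* is a unitary $V$ which commutes with $U$, fixes $\Omega$ and normalizes $\mathcal M$. We call $B$ *local* if $B=B_0V\in\mathcal M(x)'$ with $B_0\in\mathcal M(y)$, for some $x,y$ and some internal symmetry $V$.

**(A3)** The local operators in $\mathcal M'$ span a $\sigma$-weakly dense subspace of $\mathcal M'$.

*Remark.* For a Haag–Kastler net with the Reeh–Schlieder property, let $\mathcal M'$ be generated by the double cone algebras in the left wedge. Then (A1) and (A3) hold with $V=1$. The factor $V$ also admits fields with Fermi or abelian fractional statistics.

Let $\Delta,J$ be the modular objects of $(\mathcal M,\Omega)$. By Borchers' theorem [Bo], $\Delta^{it}$ acts on translations as the boost of rapidity $-2\pi t$, and $JU(x)J=U(-x)$. Let $E_b$ project onto the mass $m_b$. We can therefore write $E_b\mathcal H=L^2(\mathbb R;\mathcal L_b)$ with $\mathcal L_b=\mathbb C^{d_b}$ and

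$$P=m_b\,p(\theta),\qquad(\Delta^s\psi)(\theta)=\psi(\theta-2\pi is),\qquad J\psi=\bar\psi .$$

An internal symmetry acts there by a constant real orthogonal matrix $\omega$. The contraction $\varepsilon$ is the standard bilinear form. We define $u_b\in(0,\pi/3]$ by $m_b=2\cos u_b$.

### 2.2 Scattering states

We use Duell's wedge-local Haag–Ruelle theory [D]. Take $A\in\mathcal M$ with $\langle\Omega,A\Omega\rangle=0$. Average it over translations with a function in $C_c^\infty(W)$, and then over the modular group with a Gaussian. Let $\mathcal M_0$ be the span of the resulting operators.

Each $A\in\mathcal M_0$ is entire for the modular group. Hence $A\Omega=A'\Omega$ for some $A'\in\mathcal M'$, and the wave function $a=E_bA\Omega$ is entire. By density and boost invariance, the values $a(\zeta)$ span $\mathcal L_b$ at every $\zeta\in\mathbb C$.

Let $\chi\in C_c^\infty$ be supported near the mass shell $m_b$, and put $\sigma=k^0-\sqrt{m_b^2+(k^1)^2}$. Define

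$$A_t=\int g_t(x)A(x)\,dx,\qquad\int g_t(x)e^{ik\cdot x}dx=\chi(k)e^{it\sigma(k)}.\tag{2.1}$$

Then $A_t\Omega$ is a one-particle vector independent of $t$, and $A_t^*\Omega=0$.

Let $C_+=\{\theta_1>\dots>\theta_n\}$ and $C_-=-C_+$. If the product of the wave functions is supported in $C_\pm$, then $A_{1,t}\cdots A_{n,t}\Omega$ converges rapidly as $t\to\pm\infty$. The limits define isometries $\Xi^{\rm out}$ on $L^2(C_+)$ and $\Xi^{\rm in}$ on $L^2(C_-)$. They intertwine translations, boosts and internal symmetries. The proofs in [D] are written for one mass. They apply here because two of our masses differ by less than $1$, so that $A_t^*\tilde A_t\Omega\in\mathbb C\Omega$ for cutoffs close to the shells.

Suppose that the incoming and outgoing states of two particles of mass $1$ span the same space. By covariance $\Xi^{\rm in}=\Xi^{\rm out}T_1$, where in general

$$(T_j\Phi)(\theta)=S_j(\theta_j-\theta_{j+1})\,\Phi(\dots,\theta_{j+1},\theta_j,\dots).$$

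Here $S(\theta)$ is unitary on $\mathcal L_1^{\otimes2}$ for $\theta>0$, and we put $S(-\theta)=S(\theta)^{-1}$. Our last assumption is the following.

**(E)** These two spaces coincide, and $S$ is continuous on $\mathbb R$.

### 2.3 The theorem

**Theorem 2.1.** *Assume (A1)–(A3) and (E). There are linear maps $\Gamma_b:\mathcal L_1^{\otimes2}\to\mathcal L_b$ with the following properties. Put $\mathcal K_1=\mathcal L_1$, $\mathcal K_b=\operatorname{ran}\Gamma_b$ for $b>1$, and $\mathcal K=\bigoplus_b\mathcal K_b$.*

*(a) $S$ extends to a meromorphic function $\mathbb C\to\operatorname{End}\mathcal K^{\otimes2}$, unitary on $\mathbb R$. It satisfies*

$$S_1(\theta)S_2(\theta+\theta')S_1(\theta')=S_2(\theta')S_1(\theta+\theta')S_2(\theta),\tag{2.2}$$

$$S(\theta)(1\otimes\Gamma_b)=(\Gamma_b\otimes1)\,S_2(\theta+iu_b)S_1(\theta-iu_b).\tag{2.3}$$

*(b) For every $n$ there is a bounded map $\Xi:L^2(\mathbb R^n;\mathcal K^{\otimes n})\to\mathcal H$ with $\Xi T_j=\Xi$ for all $j$, which equals $\Xi^{\rm out}$ on $C_+$ and $\Xi^{\rm in}$ on $C_-$. Thus the scattering of these particles is elastic and factorized.*

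*(c) For local $B$, define $F_n$ by $\langle\Omega,B\,\Xi\Phi\rangle=\int F_n\Phi$. Then $F_n$ is meromorphic on $\mathbb C^n$, with poles only on hyperplanes $\theta_i-\theta_j=c$, and satisfies (I) and (II). If the first two vectors lie in $\mathcal L_1$, it satisfies (III) and (IV). In that case these poles are at most simple, and they are the only poles $\theta_2-\theta_1=c$ with $0\le\operatorname{Im}c\le\pi$.*

A translation of $B$ multiplies $F_n$ by an exponential of the total momentum, which does not affect these statements. We therefore always take $B\in\mathcal M'$. By a *hyperplane* we shall mean one of the form $\theta_i-\theta_j=c$.

## 3 Crossing of one particle

For $B\in\mathcal M'$, let $F^{\rm out}$ and $F^{\rm in}$ be the square integrable kernels of $\langle\Omega,B\,\Xi^{\rm out}\Phi\rangle$ and $\langle\Omega,B\,\Xi^{\rm in}\Phi\rangle$. Let $\Sigma=\{-\pi<\operatorname{Im}\zeta<0\}$. A function on a part of $\Sigma$ is *moderate* if it is bounded by $C(\cosh\operatorname{Re}\zeta/|\sin\operatorname{Im}\zeta|)^L$ for some $C,L$. Put

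$$q(\theta)=\prod_b(2+2\cosh\theta-m_b^2).$$

We call $B$ *smooth* if it is norm-smooth under translations and boosts.

**Proposition 3.1.** *Let $B\in\mathcal M'$.*

*(i) Let $\Psi$ have energy-momentum in a compact set $X$. There is $K$, depending only on $X$, such that the wave function $(E_bB\Psi)(\theta)$, for $|\theta|>K$, is the boundary value at $\theta-i\pi$ of a moderate holomorphic function on $\Sigma\cap\{|\operatorname{Re}\zeta|>K\}$.*

*If $\Psi=\Xi^{\rm out}\varphi$ with $\varphi$ a product of test functions, the boundary value at real $\theta>K$ is $\int F^{\rm out}(\theta,\theta')\varphi(\theta')d\theta'$. The same holds for incoming states and $\theta<-K$.*

*(ii) Let $B$ be smooth with $\langle\Omega,B\Omega\rangle=0$, and consider two particles of mass $1$. There is a function $F(\zeta,\theta_2)$ such that $q(\zeta-\theta_2)F$ is holomorphic and moderate in $\zeta\in\Sigma$, locally uniformly in $\theta_2\in\mathbb R$. Its boundary value at $\theta_1-i\pi$ is the kernel of $E_1BE_1$. Its boundary value at real $\theta_1$ is $F^{\rm out}$ for $\theta_1>\theta_2$ and $F^{\rm in}$ for $\theta_1<\theta_2$. If $E_bB^*\Omega=0$, the $b$-th factor of $q$ can be omitted.*

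Boundary values are taken in the sense of distributions. This proposition uses only (A1) and (A2). It is a one-sided, two-dimensional version of classical results [JL, BEG], and we prove it in Section 7.1.

## 4 Products of one-particle vectors

### 4.1 The product and the crossing rules

We use Haagerup's spaces $L^p(\mathcal M)$, $0<p\le\infty$ [Te]. They lie in one associative $*$-algebra of measurable operators, and multiplication $L^p\times L^{p'}\to L^{p''}$ is continuous for $1/p''=1/p+1/p'$. The space $L^1$ is the predual of $L^\infty=\mathcal M$ through a functional $\operatorname{tr}$, with $\operatorname{tr}(xy)=\operatorname{tr}(yx)$ for conjugate exponents.

We identify $\mathcal H$ with $L^2(\mathcal M)$. Then $J\xi=\xi^*$, the algebras $\mathcal M$ and $\mathcal M'$ act by left and right multiplication, and $\Omega=h^{1/2}$. Since $h$ has full support, its powers can be cancelled on either side. For $s\ge0$ and $\xi\in D(\Delta^s)$,

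$$h^s\xi=(\Delta^s\xi)\,h^s.\tag{4.1}$$

Indeed, this holds for $\xi=A\Omega$ with $A$ entire, and these vectors form a core.

Let $\mathcal G_n$ be the linear span of the functions $\exp\sum_j(-\theta_j^2+c_j\theta_j)\,v$, with $c\in\mathbb C^n$ and $v$ a constant tensor. It is stable under multiplication by $e^{\pm\theta_j}$ and under the substitution $\tau_j:\theta_j\mapsto\theta_j-i\pi$. Define a linear map $\mu:\mathcal G_n\to L^{2/n}(\mathcal M)$ by

$$\mu(\psi_1\otimes\dots\otimes\psi_n)=(\Delta^{(n-1)/2}\psi_1)\cdots(\Delta^{1/2}\psi_{n-1})\,\psi_n .$$

Formally this is $h^{(n-1)/2}G_1\cdots G_n\Omega$, where $G_j$ is the polarization-free generator of $\psi_j$.

A *zero factor* is a function $Z_n=\prod_{i<j}z(\theta_i-\theta_j)$, where $z$ is a nonzero polynomial in $\cosh2\theta$. It is symmetric and invariant under all $\tau_j$.

A *type* $w$ is a multiset of $n$ labels from $\{1,\dots,r\}$. Let $\mathcal K^w$ be the sum of the spaces $\mathcal K_{b_1}\otimes\dots\otimes\mathcal K_{b_n}$ over the orderings of $w$. The spaces $\mathcal K_b$ with $b>1$ will be supplied by Proposition 4.3. We call $w$ *good* if two conditions hold for $\mathcal K^w$-valued functions.

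**(G1)** For each pair $a,b$ in $w$ there is a meromorphic $S(\theta):\mathcal K_a\otimes\mathcal K_b\to\mathcal K_b\otimes\mathcal K_a$, unitary on $\mathbb R$, with $S(\theta)S(-\theta)=1$. The map $\Xi$ of Theorem 2.1(b) exists.

**(G2)** For some zero factor, $\mu(\Phi)=h^{(n-1)/2}\,\Xi\Phi$ for all $\Phi\in Z_n\mathcal G_n$.

Types with $n=1$ are good, and for $n=0$ we put $\Xi1=\Omega$. The map $\Xi$ inherits the covariance of $\Xi^{\rm out}$. Finitely many good types have a common $z$.

Let $k+l=n$. Whenever the maps $\Xi$ involved exist, define

$$\nu_k(\Phi'\otimes\Phi'')=(\Delta^{1/2}\Xi\Phi')(\Xi\Phi'')\in L^1(\mathcal M),\qquad f_{k,l}(\Phi'\otimes\Phi'')=\langle J\Xi\Phi',B\,\Xi\Phi''\rangle .$$

Here $\Phi'$ has $k$ variables and $\Phi''$ has $l$. Then $f_{k,l}$ is a tempered distribution. We call its first $k$ variables the *bra* and the others the *ket*. It satisfies (I) within each group. If $B$ is right multiplication by $Y\in\mathcal M$, then

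$$\operatorname{tr}\bigl(\nu_k(\Phi)Y\bigr)=f_{k,l}(\tau_1\cdots\tau_k\Phi).\tag{4.2}$$

**Lemma 4.1.** *Suppose that all proper subtypes of $w$ are good. Then $\nu_1=\dots=\nu_{n-1}$ on $Z_n\mathcal G_n$. If $w$ satisfies (G1), then $\nu_0=\nu_n$, and (G2) is equivalent to $\nu_0=\nu_1$.*

*Proof.* An element of $Z_n\mathcal G_n$ is a finite sum of products $\Phi'\otimes\Phi''$ with $\Phi'\in Z_k\mathcal G_k$ and $\Phi''\in Z_l\mathcal G_l$. For $k,l\ge1$, (G2) and (4.1) give

$$\mu(\Phi'\otimes\Phi'')=h^{(k-1)/2}(\Delta^{l/2}\Xi\Phi')\,h^{(l-1)/2}\,\Xi\Phi''=h^{(n-2)/2}\nu_k(\Phi'\otimes\Phi'').$$

Now cancel the power of $h$. The remaining assertions follow from $\nu_0(\Phi)=h^{1/2}\Xi\Phi$ and (4.1). $\square$

We say that a distribution $f$ *continues in $\theta_j$* to $g$ if they are the boundary values at $\theta_j$ and $\theta_j-i\pi$ of a distribution holomorphic in $\theta_j\in\Sigma$. For $f,g$ of at most exponential growth, this follows from

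$$f(\Phi)=g(\tau_j\Phi)\quad\text{for all }\Phi\in\mathcal G_n.\tag{4.3}$$

Indeed, take $\Phi=\Phi_0e^{i\xi\cdot\theta}$ with $\Phi_0$ Gaussian. Then the Fourier transform of $\Phi_0f$ is polynomially bounded, and stays so after multiplication by $e^{-\pi\xi_j}$.

**Lemma 4.2.** *Let $B\in\mathcal M'$ be local, and let all proper subtypes of $w$ be good. The distributions $Z_nf_{k,l}$ obey two rules.*

- **(R)** *Continuation in the first ket variable makes it the last bra variable.*
- **(L)** *Continuation in the first bra variable makes it the last ket variable, and applies $\omega^{-1}$ to its vector.*

*Here the bra and the ket must be nonempty before and after the move. If $w$ is good, this restriction is not needed.*

*Proof.* Rule (R) follows from Lemma 4.1, (4.2) and (4.3). For $B_0\in\mathcal M$ and $\xi,\eta\in\mathcal H$ we have $\operatorname{tr}(B_0\xi\eta)=\langle J\eta,B_0\xi\rangle$. Pairing the same identities $\nu_k=\nu_{k+1}$ with $B_0$ therefore gives (L) for $B_0$, with $\omega=1$.

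Translating $B_0$ by $y$ multiplies its kernel by $e^{iy\cdot(P_{\rm bra}-P_{\rm ket})}$. This preserves (L), since $p(\theta-i\pi)=-p(\theta)$. Finally, the factor $V$ in $B=B_0V$ applies $\omega$ to every ket vector. $\square$

### 4.2 Two lightest particles

For two particles of mass $1$, define $\Xi$ as $\Xi^{\rm out}$ on $C_+$ and $\Xi^{\rm in}$ on $C_-$.

**Proposition 4.3.** *There are linear maps $\Gamma_b:\mathcal L_1^{\otimes2}\to\mathcal L_b$ such that $\mu(\Phi)=h^{1/2}\Theta(\Phi)$ for every $\mathcal L_1^{\otimes2}$-valued $\Phi\in\mathcal G_2$, where*

$$\Theta(\Phi)=\Xi\Phi+\Bigl(\int\varepsilon\,\Phi(\theta-i\pi,\theta)\,d\theta\Bigr)\Omega+\sum_b\Gamma_b\Phi(\cdot-iu_b,\cdot+iu_b).\tag{4.4}$$

*Proof.* Smooth operators are $\sigma$-weakly dense in $\mathcal M'$. By (4.2) it suffices to prove $f_{1,1}(\tau_1\Phi)=\langle\Omega,B\Theta(\Phi)\rangle$ for them. This is clear for $B=1$, so we assume $\langle\Omega,B\Omega\rangle=0$ and use Proposition 3.1(ii).

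The upper boundary value of $F$ differs from the $L^2$ function $f_{0,2}$ by a distribution supported on the diagonal. After smearing along the diagonal, the Fourier transform of this distribution is a polynomial. The localized Fourier transform of a boundary value decreases rapidly on a half-line. The polynomial is thus square integrable on a half-line, and vanishes.

Take $\Phi$ Gaussian in $\theta_1$ and compactly supported in $\theta_2$. Shifting the $\theta_1$ contour gives

$$f_{1,1}(\tau_1\Phi)=f_{0,2}(\Phi)+\sum_b\int\gamma^B_b(\theta)\,\Phi(\theta-2iu_b,\theta)\,d\theta,\tag{4.5}$$

where $\gamma_b^B$ is $2\pi i$ times a residue of $F$.

Fix $b$, and define $\beta^B$ by $\langle\Omega,B\eta\rangle=\int\beta^B\eta$ for $\eta\in E_b\mathcal H$. By Proposition 3.1(ii), $\beta^B=0$ implies $\gamma_b^B=0$. Let $\mathcal O$ be the algebra of functions

$$\hat g(\theta)=\int_0^\infty g(s)\exp(-im_be^\theta s)\,ds,$$

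with $g$ a Schwartz function supported in $[0,\infty)$. Averaging $B$ with $g$ over the ray $(x^+,x^-)=(s,0)$ gives a smooth element of $\mathcal M'$. It multiplies $\beta^B$ by $\hat g(\theta)$. It multiplies $\gamma_b^B$ by $\hat g(\theta-iu_b)$, because $e^{\theta-2iu_b}+e^\theta=m_be^{\theta-iu_b}$.

The components of $\beta^B$ belong to $\mathcal O$. Indeed, all functions $e^{j\theta}\partial_\theta^l\beta^B$, $j\in\mathbb Z$, lie in the Hardy space of $\Sigma$ by modular theory, and the Paley–Wiener theorem applies in the variable $e^\theta$.

Choose $B_1,\dots,B_{d_b}$ with $\det(\beta^{B_i})\not\equiv0$. Cramer's rule gives a linear relation among $\beta^B$ and the $\beta^{B_i}$ with coefficients in $\mathcal O$. The same relation, with coefficients evaluated at $\theta-iu_b$, then holds for the functions $\gamma_b$. Hence

$$\gamma_b^B(\theta)=\beta^B(\theta-iu_b)\,\Gamma_b(\theta)$$

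with $\Gamma_b$ independent of $B$. Boost covariance makes $\Gamma_b$ constant. Now (4.5) extends by continuity to $\Phi\in\mathcal G_2$. Shifting $\theta$ by $iu_b$ in the last integral proves the assertion. $\square$

Replacing $B$ by $V^*BV$ shows that $\omega\Gamma_b=\Gamma_b(\omega\otimes\omega)$. Thus internal symmetries preserve $\mathcal K$.

**Proposition 4.4.** *The type $\{1,1\}$ is good.*

*Proof.* Put $z_0(\theta)=\prod_b(\cosh^2\theta-\cos^22u_b)$. Condition (G2) follows from (4.4) with $z=z_0\sinh^2\theta$. It remains to show that $S$ is meromorphic.

For $\psi\in\mathcal G_1$, Proposition 4.3 and (4.1) give $\psi^*\psi=h^{1/4}yh^{1/4}$ with $y\in L^2(\mathcal M)$. The set $h^{1/4}\mathcal M_+h^{1/4}$ is dense in the self-dual cone $L^2_+$, so $y\ge0$. Thus $|\psi|=|y^{1/2}h^{1/4}|$, and polar decomposition gives $\psi=x(\psi)h^{1/4}$ with a unique $x(\psi)\in L^4$. Cancelling powers of $h$, we find

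$$\Theta(\psi_1\otimes\psi_2)=x(\psi_1)\,x(\Delta^{-1/4}\psi_2).$$

Put $\psi^\sharp=J\Delta^{1/2}\psi$. Since $\mu(\psi_1\otimes\psi_2)^*=\mu(\psi_2^\sharp\otimes\psi_1^\sharp)$, we have

$$\bigl\langle\Theta(\psi_2^\sharp\otimes\psi_1^\sharp),\Theta(\psi_3\otimes\psi_4)\bigr\rangle=\operatorname{tr}\,x(\Delta^{1/2}\psi_1)\,x(\Delta^{1/4}\psi_2)\,x(\psi_3)\,x(\Delta^{-1/4}\psi_4).$$

The left side is invariant under simultaneous complex boosts. By cyclicity of the trace, it is therefore unchanged when $(\psi_1,\psi_2,\psi_3,\psi_4)$ is replaced by $(\Delta^{-1}\psi_4,\psi_1,\psi_2,\psi_3)$.

We evaluate this identity using (4.4) and $\Xi^*\Xi=1+T_1$. The vacuum term and the term coming from $1$ are interchanged, so they cancel. Take $\psi_j=\phi_jv_j$ with $\phi_j$ Gaussian and $v_j$ real, and put

$$\kappa(\theta)=\int\phi_2(t+\theta-i\pi)\,\phi_4(t+\theta)\,\phi_1(t-i\pi)\,\phi_3(t)\,dt .$$

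The replacement turns $\kappa(\theta)$ into $\kappa(i\pi-\theta)$. Define $Y^\times$ by $\langle v_2\otimes v_1,Y^\times v_3\otimes v_4\rangle=\langle v_1\otimes v_4,Yv_2\otimes v_3\rangle$. The remaining terms give

$$\int S(\theta)\kappa(\theta)d\theta+\sum_b\Gamma_b^*\Gamma_b\,\kappa(2iu_b)=\int S(\theta)^\times\kappa(i\pi-\theta)d\theta+\sum_b(\Gamma_b^*\Gamma_b)^\times\kappa(i\pi-2iu_b).$$

Every function $e^{-\theta^2+c\theta}$ occurs as $\kappa$. So we may replace $\kappa$ by $z_0\kappa$, which removes both sums. As in (4.3), $z_0S$ extends holomorphically to $0<\operatorname{Im}\theta<\pi$, with $S(i\pi-\theta)=S(\theta)^\times$.

The boundary values are continuous, and they are unitary on $\mathbb R$. Schwarz reflection therefore extends $S$ across $\mathbb R$. Repeated use of $S(-\theta)=S(\theta)^{-1}$ and $S(i\pi-\theta)=S(\theta)^\times$ extends it meromorphically to $\mathbb C$. $\square$

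## 5 Induction on the number of particles

In this section $B\in\mathcal M'$ is local, and all proper subtypes of $w$ are good.

### 5.1 Meromorphic continuation

We use the following form of the tube theorem ([K]; see [BC] and [C, Lemma C.1]). Take a connected graph in $\mathbb R^n$ with edges parallel to the axes. Suppose that a distribution on $\mathbb R^n+iy$ is given for each vertex $y$, and that the two distributions at the ends of each edge are related by holomorphic continuation in the corresponding variable. Then they extend to one holomorphic function on the tube over the interior of the convex hull. No growth condition is required.

**Lemma 5.1.** *Let $n\ge3$, or let $w$ be good. There is a meromorphic function $F_n$ on $\mathbb C^n$ which satisfies (I), (II) and*

$$F_n(\theta_1-i\pi,\dots,\theta_k-i\pi,\theta_{k+1},\dots,\theta_n)=f_{k,n-k}(\theta)\tag{5.1}$$

*for $1\le k\le n-1$ and real $\theta$ outside a locally finite family of hyperplanes. If $w$ is good, (5.1) holds also for $k=0,n$. The poles of $F_n$ lie on a locally finite family of hyperplanes. Both families, and bounds for the orders of the poles, are independent of $B$.*

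*Proof.* Let $y\in\mathbb Z^n$ label the plane $\operatorname{Im}\theta=-\pi y$. We assign its odd coordinates to the bra and its even coordinates to the ket. Call $y$ *allowed* if both kinds occur; if $w$ is good, allow every $y$. The nearest neighbour graph on the allowed points is connected, and its convex hull is $\mathbb R^n$.

At an allowed point, the kernels for different orderings of the bra and the ket are related by products of matrices $S(\theta_i-\theta_j)$. For each edge we can choose orderings such that (R), (L) or the reverse of one of them applies.

Take a finite tree in this graph, rooted at $(1,0,\dots,0)$, and start there with $Z_nf_{1,n-1}$. Reorder the variables at each vertex and apply Lemma 4.2 along each edge. Every expression obtained is a combination of components of the $Z_nf_{k,l}$. Its coefficients are polynomials in entries of matrices $S(\theta_i-\theta_j+i\pi l')$, $l'\in\mathbb Z$.

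By Weierstrass' theorem there is $D=\prod_{i<j}d_{ij}(\theta_i-\theta_j)$, with nonzero entire $d_{ij}$ independent of $B$, which clears the poles of all these coefficients. After multiplication by $D$, the data satisfy the hypothesis of the tube theorem. We divide the resulting holomorphic function by $DZ_n$ and let the trees exhaust the graph. This gives $F_n$, with (5.1) for $k=1$.

Continuation along an edge is unique. So (R) gives (5.1) for the other $k$, and (L) gives (II). For $n\ge3$, equation (I) follows from (5.1), with $k=1$ if $j\ge2$ and with $k=n-1$ if $j\le n-2$. For good $w$ it follows from the case $k=0$. $\square$

### 5.2 Identification with scattering states

**Lemma 5.2.** *The analytic wave front set of $F^{\rm out}$ on $C_+$ contains no pair $(\theta,\xi)$, $(\theta,-\xi)$. The same is true of $F^{\rm in}$ on $C_-$.*

This form of macrocausality is proved in Section 7.2.

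**Lemma 5.3.** *Let $n\ge2$. Let $F$ be meromorphic on $\mathbb C^n$ with poles on hyperplanes, and suppose that it satisfies (5.1) for $k=1$. Then $F=F^{\rm out}$ on $C_+$ and $F=F^{\rm in}$ on $C_-$.*

*Proof.* Choose a point of $C_+$ with $\theta_1$ large. Choose it generically, so that the segment from $\theta_1$ to $\theta_1-i\pi$ meets no exceptional hyperplane. Smear the other variables near this point. By Proposition 3.1(i), $f_{1,n-1}$ continues along the segment to $F^{\rm out}$. Hence $F=F^{\rm out}$ on an open subset of $C_+$.

Let $D$ be a nonzero entire function clearing the poles of $F$. By Lemma 5.2, the analytic wave front set of $D(F-F^{\rm out})$ contains no pair of opposite covectors. On the other hand, both normals to the support of a distribution belong to its analytic wave front set [H, Theorem 8.5.6]. Since $C_+$ is connected, the support is empty. The argument on $C_-$ is the same. $\square$

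**Proposition 5.4.** *If $n\ge3$ and all proper subtypes of $w$ are good, then $w$ is good.*

*Proof.* Define $\Xi$ on each chamber by moving to $C_+$ with a product of the $T_j$ and applying $\Xi^{\rm out}$. By (I) and Lemma 5.3,

$$\langle\Omega,B\,\Xi\Phi\rangle=\int F_n\Phi$$

for all local $B\in\mathcal M'$. The vectors $B^*\Omega$ are total by (A3). Hence $\Xi T_j=\Xi$, and $\Xi=\Xi^{\rm in}$ on $C_-$. This proves (G1). It also shows that $F_n$ is square integrable on $\mathbb R^n$, so it has no pole $\theta_i-\theta_j=c$ with $c$ real.

Next put $f=Z_nf_{1,n-1}$ and fix $j\ge2$. We may place $\theta_j$ first or last in the ket. This costs a product of $S$-matrices, which is independent of $\theta_1$ and analytic near real points. By (R) and the reverse of (L), $f$ continues in $\theta_j$ to both strips $0<\pm\operatorname{Im}\theta_j<\pi$, apart from the poles of these matrices. In particular it is holomorphic in $\theta_j$ across the real axis.

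Off the exceptional hyperplanes this continuation equals $Z_nF_n$. Integrating in $\theta_j$ around a generic point of a hyperplane, we see that $Z_nF_n$ has no pole $\theta_j-\theta_1=c$ with $0<\operatorname{Im}c<2\pi$. Therefore $Z_nF_n$ is holomorphic near $\overline\Sigma\times\mathbb R^{n-1}$.

On $\operatorname{Im}\theta_1=-\pi$, its difference from $f$ is holomorphic in each of $\theta_2,\dots,\theta_n$ and is annihilated by the function $D$ from the proof of Lemma 5.1. Each factor of $D$ involves one of these variables, so it can be cancelled. Thus the two boundary values of $Z_nF_n$ are exactly $Z_nf_{0,n}$ and $Z_nf_{1,n-1}$.

Now smear $\theta_2,\dots,\theta_n$ with a test function. By Proposition 3.1(i) the result is moderate for large $|\operatorname{Re}\theta_1|$. We may therefore shift the $\theta_1$ contour against a Gaussian. By continuity in the other variables,

$$f_{0,n}(\Phi)=f_{1,n-1}(\tau_1\Phi)\qquad(\Phi\in Z_n\mathcal G_n).$$

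By (4.2) and (A3) this means $\nu_0=\nu_1$, and Lemma 4.1 gives (G2). $\square$

## 6 Residues and bound states

**Lemma 6.1.** *Let $w$ be good, and let the first two vectors lie in $\mathcal L_1$. Then (III) and the last assertion of Theorem 2.1(c) hold. Put*

$$r_b(\theta,\theta')=-2\pi i\operatorname*{res}_{\theta_2=\theta+iu_b}F_n(\theta-iu_b,\theta_2,\theta'),\qquad\theta'=(\theta_3,\dots,\theta_n).$$

*Then, at real points outside a locally finite family of hyperplanes independent of $B$,*

$$r_b(\theta-i\pi,\theta')=f_{1,n-2}(\theta,\theta')\,(\Gamma_b\otimes1).\tag{6.1}$$

*If $n=3$ and the last two vectors lie in $\mathcal L_1$, the corresponding residue in those variables satisfies $r_b(\theta_1-i\pi,\theta)=f_{1,1}(\theta_1,\theta)(1\otimes\Gamma_b)$.*

*Proof.* Put $Z'=Z_n/z(\theta_1-\theta_2)$, and let $\Phi\in Z'\mathcal G_n$. We repeat the proof of Lemma 4.1 for $k=1,2$, using Proposition 4.3 for the first pair. This gives

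$$f_{1,n-1}(\tau_1\Phi)=f_{2,n-2}(\tau_1\tau_2\Phi)+\int F_{n-2}(\theta')\,\varepsilon_{12}\Phi(\theta-i\pi,\theta,\theta')\,d\theta\,d\theta'+\sum_bf_{1,n-2}(\tau_1\Phi_b),\tag{6.2}$$

where $\Phi_b(\theta,\theta')=\Gamma_b\Phi(\theta-iu_b,\theta+iu_b,\theta')$.

If $\Phi$ is a multiple of $q(\theta_1-\theta_2)$, the last sum vanishes and (4.3) applies in $\theta_2$. So $F_n$ has at most simple poles at $\theta_2-\theta_1=2iu_b$, and no other pole $\theta_2-\theta_1=c$ with $0<\operatorname{Im}c<\pi$. Moreover, where $Z'\ne0$,

$$f_{1,n-1}(\theta_1,\theta_2,\theta')=F_n(\theta_1-i\pi,\theta_2-i0,\theta')+\delta(\theta_1-\theta_2)F_{n-2}(\theta')\,\varepsilon_{12}.$$

Now apply the same reasoning to the last pair in the order $(\theta',\theta_2,\theta_1)$, and pair with $B_0$ as in the proof of (L). We obtain

$$f_{1,n-1}(\theta_1,\theta',\theta_2)=F_n(\theta_1-i\pi,\theta',\theta_2+i0)+\delta(\theta_1-\theta_2)F_{n-2}(\theta')\,\varepsilon_{1n}\omega_n .$$

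Multiply this by $S_{n-1}(\theta_n-\theta_2)\cdots S_2(\theta_3-\theta_2)$ and subtract. The jump of $F_n$ across $\operatorname{Im}(\theta_2-\theta_1)=\pi$ is $\delta(\theta_1-\theta_2)$ times the right side of (III). Hence the only pole there is the simple one with residue (III).

Next let $\Phi$ contain all factors of $q$ except the $b$-th, and shift the $\theta_2$ contour in (6.2). The Fourier bounds following (4.3) justify the shift. The residue term must equal $f_{1,n-2}(\tau_1\Phi_b)$. This is an identity of the form (4.3) between $Z'r_b$ on $\operatorname{Im}\theta=u_b-\pi$ and $Z'f_{1,n-2}(\Gamma_b\otimes1)$ on $\operatorname{Im}\theta=-\pi$. Uniqueness of continuation gives (6.1).

For the last assertion we again compare $k=1$ and $k=2$, this time using Proposition 4.3 for the last pair. The $\theta_2$ contour now meets the pole $\theta_2=\theta_3-2iu_b$, and the rest is unchanged. $\square$

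**Proposition 6.2.** *If $\{1,a\}$ is good and $b>1$, then $\{b,a\}$ is good.*

*Proof.* The type $\{1,1,a\}$ is good by Propositions 4.4 and 5.4. By Lemma 6.1 the two residues of $F_3$ factor through $\Gamma_b$. They define a meromorphic $F_2$ on $\mathcal K_b\otimes\mathcal K_a$ and on $\mathcal K_a\otimes\mathcal K_b$, which satisfies (5.1) for $k=1$. Lemma 5.3 identifies it with $F^{\rm out}$ and $F^{\rm in}$.

By (I) we have $F_3(\theta_1,\theta_2,\theta_3)S_2(\theta_2-\theta_3)S_1(\theta_1-\theta_3)=F_3(\theta_3,\theta_1,\theta_2)$. Taking the residue gives

$$F_2(\theta,\theta')(\Gamma_b\otimes1)\,S_2(\theta-\theta'+iu_b)S_1(\theta-\theta'-iu_b)=F_2(\theta',\theta)(1\otimes\Gamma_b).\tag{6.3}$$

Define $S$ on $\mathcal K_a\otimes\mathcal K_b$ by (2.3), using a right inverse of $\Gamma_b$. Define $\Xi$ by $\Xi^{\rm out}$ and $\Xi^{\rm in}$. Since (6.3) holds for all local $B$, we get $\Xi T_1=\Xi$ away from the poles of $S$.

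The map $\Xi$ is isometric on each chamber. Hence $S$ is unitary on $\mathbb R$ and has no real poles. We define it on $\mathcal K_b\otimes\mathcal K_a$ by $S(\theta)=S(-\theta)^{-1}$; for $a=b$ this relation already holds by the same isometry. This proves (G1).

By Proposition 3.1(i) and boost covariance, there is $K$ independent of $B$ with the following property. For $|\operatorname{Re}(\theta_1-\theta_2)|>K$, the function $F_2$ is holomorphic in $\theta_1\in\Sigma$, with boundary values $f_{0,2}$ and $f_{1,1}$. In the remaining part of the closed strip there are finitely many exceptional values of $\theta_1-\theta_2$. The orders of the poles and of the distribution $f_{1,1}$ are bounded independently of $B$.

Choose $z$ vanishing to sufficiently high order at these values. Then $Z_2F_2$ is holomorphic in $\theta_1\in\Sigma$, with boundary values $Z_2f_{0,2}$ and $Z_2f_{1,1}$. The last paragraph of the proof of Proposition 5.4 gives (G2). $\square$

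*Proof of Theorem 2.1.* The type $\{1,1\}$ is good. Proposition 6.2 shows first that all $\{b,1\}$ are good, and then that all $\{b,a\}$ are good. By Proposition 5.4 every type is good, which proves (b).

Lemmas 5.1 and 6.1 give (c) except for (IV). By (6.1) and (5.1), the two sides of (IV) agree at generic points of $(\mathbb R-i\pi)\times\mathbb R^{n-2}$, so they are equal.

The operators $T_1T_2T_1$ and $T_2T_1T_2$ both carry functions on $C_-$ to functions on $C_+$, and both preserve $\Xi$. Since $\Xi^{\rm out}$ is injective, (2.2) follows. Finally, (I) and (IV) give (6.3) for every $b$. Comparing it with (I) for $F_2$ and using the same injectivity gives (2.3). $\square$

## 7 Proofs of the analytic estimates

### 7.1 Proof of Proposition 3.1

Write $m$ for the mass of the crossed particle. Take $A\in\mathcal M_0$, with wave function $a$ of that mass, and put

$$C(x)=\langle\Omega,[A(x),B]\Psi\rangle,\qquad R^\pm(k)=\pm\int_{\pm x^->0}e^{ik\cdot x}C(x)\,dx .$$

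In case (ii), $\Psi$ is a state of sharp rapidity $\theta_2$. This makes sense because the one-particle wave function of $[A(x),B]^*\Omega$ has Sobolev $H^1$ norm $O(1+|x|)$. The estimates below are then locally uniform in $\theta_2$.

The function $C$ vanishes on $W$. Hence $R^+$ is holomorphic for $\operatorname{Im}k_\pm>0$. The distribution $R^-$ is holomorphic in $k_-$ for $\operatorname{Im}k_-<0$. Their difference is the Fourier transform of $C$. Its first term is supported in $\operatorname{sp}P\setminus\{0\}$, and its second in $X-\operatorname{sp}P$.

**Extension.** Suppose that $QR^+=QR^-$ on a rectangle $I_+\times I_-$, for a polynomial $Q$. Map the plane cut along $\mathbb R\setminus I_\pm$ onto $|\operatorname{Im}\zeta_\pm|<\pi$ by the logarithm of a real Möbius transformation, preserving the upper half-plane. Put $\beta_\pm=\operatorname{Im}\zeta_\pm$. Then $\pi-|\beta_\pm|$ is the angle subtended by $I_\pm$ at $k_\pm$.

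The functions $QR^\pm$ fit together on the tube over $(0,\pi)^2\cup(\{0\}\times(-\pi,\pi))$. Divide by a high power of $\cosh(\zeta_+/4)\cosh(\zeta_-/4)$, so that all boundary values are tempered. The Fourier transform in $\operatorname{Re}\zeta$, multiplied by $e^{-\beta\cdot\xi}$, is then tempered for $\beta$ in the closure of this set. It is therefore tempered for $\beta$ in the convex hull.

By the theory of the Laplace transform [SW, Chapter 2], $QR^+$ extends holomorphically to

$$0<\beta_+<\pi,\qquad\beta_+-\pi<\beta_-<\pi .$$

It grows at most exponentially in $\operatorname{Re}\zeta$, and polynomially in the inverse distance to the boundary.

Consider the complex mass shell $k_-=m^2/k_+$ with $\operatorname{Im}k_+>0$. Put $I'=\{m^2/y:y\notin I_-\}$. There

$$\pi-\beta_++\beta_-=\operatorname{Im}k_+\Bigl(\int_{I_+}-\int_{I'}\Bigr)\frac{dy}{|k_+-y|^2}.\tag{7.1}$$

We choose rectangles for which this is at least $c\operatorname{Im}k_+/(1+|k_+|^2)$ with $c>0$.

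- In case (i), take $Q=\prod_b(k^2-m_b^2)$, $I_+=(s,s')$ and $I_-=(-\infty,4/s')$. Here $s>\max_Xk_+$ and $s'-s>m^2s'/4$, which is possible because $m<2$. Then $I_+$ is longer than $I'$, so the bound holds for large $|k_+|$. At the real points of this part of the shell the boundary value is $QR^+$. Interchanging the roles of the two intervals treats small $|k_+|$, where the boundary value is $QR^-$.

- In case (ii), boost to $\theta_2=0$ and put $p=(1,1)$. Take $Q=\prod_b(k^2-m_b^2)((p-k)^2-m_b^2)$, $I_+=(-1,s)$ and $I_-=(-1,4/s)$, with any $s>0$. This rectangle misses both continua. The closure of $I'$ is $[-1,s/4]$, so the bound holds for all $k_+$. The boundary value is $QR^+$ for $k_+<-1$ and $QR^-$ for $-1<k_+<0$. For $k_+>0$ it is one of the two, and the endpoints $s/4$ and $s$ can be avoided by varying $s$. If $E_bB^*\Omega=0$, the factor $(p-k)^2-m_b^2$ is not needed.

Let $\rho_A(\zeta)$ be the restriction of the continuation of $(k^2-m^2)R^+$ to $k=-mp(\zeta)$, $\zeta\in\Sigma$. It has the holomorphy and growth properties claimed in the proposition.

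**Boundary values.** At the real points considered, the bound on (7.1) puts the tangent of the shell strictly inside the cone of holomorphy. So the conormals of the shell are not in the wave front set of the relevant $QR^\pm$. This distribution can be restricted to the shell, and restriction commutes with taking boundary values.

Let $\chi$ be supported near such a point. Put $\sigma=k^0\mp\sqrt{m^2+(k^1)^2}$ near the positive or negative shell. The function $g_t(x)=\int e^{ik\cdot x-it\sigma}\chi\,dk$ is concentrated along $x=t(1,k^1/k^0)$. Hence $\langle R^+,\chi e^{-it\sigma}\rangle$ tends to $0$ as $t\to-\infty$, and equals $\int g_tC+o(1)$ as $t\to+\infty$. Integrating its derivative over $t$ gives

$$\lim_{t\to+\infty}\int g_tC=-2\pi i\,\langle\sigma R^+,\chi\,\delta(\sigma)\rangle .\tag{7.2}$$

For $R^-$ the same formula holds with $t\to-\infty$. The right side is $\pm c_0\int\rho_A\chi\,d\theta$ on the positive or negative shell, with a universal constant $c_0\ne0$.

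On the positive shell only the first term of the commutator contributes, by the spectral condition. It gives $a(\theta-i\pi)\cdot(E_bB\Psi)(\theta)$. On the negative shell only the second term contributes, and it contains the operator (2.1). It gives $-a(\theta)\cdot F^{\rm out}$ or $-a(\theta)\cdot F^{\rm in}$. In case (ii) we smear in $\theta_2$ before taking these limits. Thus a fixed multiple of $\rho_A$ has the asserted boundary values, contracted with $a(\zeta)$.

**Removing $a$.** Near each point of the segment $[-i\pi,0]$, choose operators whose wave functions form a basis, and solve for $F$. The result is independent of the choice, by uniqueness of boundary values. Finitely many such families and their boosts cover $\overline\Sigma$. Under a boost the constants above grow at most exponentially, so $F$ is moderate. $\square$

### 7.2 Proof of Lemma 5.2

Fix $\theta^0\in C_+$ and $\xi^0\ne0$. For $(\theta^1,\xi)$ near $(\theta^0,\xi^0)$ and $\lambda\ge1$, consider the wave packets

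$$\varphi_j(\theta)=\chi(\theta-\theta_j^0)\,c_j(\theta)\,e^{-\lambda(\theta-\theta_j^1)^2-i\lambda\xi_j\theta}.$$

Here $\chi$ is a cutoff of small support, equal to $1$ near $0$. The amplitude $c_j$ is bounded and holomorphic on a small disc, with values in the part of $\mathcal K$ of mass $m^{(j)}$. We write $\approx$ for equality up to $O(e^{-c\lambda})$, uniformly in $(\theta^1,\xi)$ and in bounded sets of amplitudes.

By the FBI criterion [Sj], $(\theta^0,\xi^0)$ is outside the analytic wave front set if

$$\langle\Omega,B\,\Xi^{\rm out}(\varphi_1\otimes\dots\otimes\varphi_n)\rangle\approx0.\tag{7.3}$$

In units of $\lambda$, the $j$-th packet moves on the line

$$y_j(s)=\frac{\xi_j}{m^{(j)}\cosh\theta_j^1}+s\tanh\theta_j^1 .$$

Replacing $\xi^0$ by $-\xi^0$ reflects these lines in the origin. We may therefore assume that the lines of $(\theta^0,\xi^0)$ do not all meet at one point with $s>0$. We prove (7.3) in this case.

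**Localization.** Create $\varphi_j$ by a finite sum of operators (2.1), including the factor $e^{-\lambda\sigma^2}$ in the momentum cutoff. Denote this sum at time $t=\lambda s$ by $A_j(s)$. Let $A'_j(s)$ be formed in the same way from the operators $A'$. Their norms are $O(\lambda^2(1+|s|)^2)$.

Fix $\delta>0$, and put $\rho=|x-\lambda(s,y_j(s))|$. If the cutoffs are narrow enough, the region $\rho>\delta\lambda(1+|s|)$ contributes at most $C_Le^{-c\lambda}(1+|s|)^{-L}$ to these operators and to their $s$-derivatives, for every $L$.

Indeed, in that region the real phase of the integral defining $g_t(x)$ has derivative at least $\rho/2$ in a fixed direction. Integration by parts gives the bound $C_L(\lambda/\rho)^L$. We may also move the contour in that direction by $i\epsilon\lambda/\rho$ times a bump function, supported where the cutoffs equal $1$. The gain in the exponent is of order $\epsilon\lambda$, and the loss from the Gaussian is of order $\epsilon^2\lambda$. Away from the centre the Gaussian is already exponentially small. For small $\epsilon$ this gives the bound $Ce^{-c\lambda}$. The geometric mean of the two bounds proves the claim.

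**Separated lines.** Suppose that $y_1(s)>\dots>y_n(s)$, with separations large compared with $\delta(1+|s|)$. Using $A_j\Omega=A_j'\Omega$ and wedge locality repeatedly, we get

$$A_1\cdots A_n\Omega\approx A_n'\cdots A_{l+1}'A_1\cdots A_l\Omega\qquad(0\le l\le n).\tag{7.4}$$

In this way a differentiated factor $\partial_sA_l$ can be brought next to $\Omega$, which it annihilates. So the ordered product is constant up to $\approx$ on time intervals, finite or infinite, on which the lines stay apart. In particular, at late times it is $\approx$ the outgoing state.

**Collisions.** Choose a small $s_0>0$ preceding all crossings at positive times, and follow the lines backwards to $s_0$. At a crossing time, the lines through one point form a consecutive block. By our assumption it has fewer than $n$ members, so its type is good.

Enclose the crossing time in a short interval, during which different blocks remain spacelike separated. By (7.4), the product over one block can be made to act directly on $\Omega$. At the end of the interval it gives, up to $\approx$, the outgoing state of that block. By (G1) this equals the incoming state of the same packets in reversed order, multiplied by an analytic matrix.

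Expand this matrix in its Taylor series at $\theta^0$, which converges absolutely on our small discs. Each term is again a product of admissible packets. Its incoming state is $\approx$ the reversed product of operators at the beginning of the interval. We treat the blocks one after another. There are finitely many crossings, so a single small $\delta$ suffices, and the same time intervals work for nearby $(\theta^1,\xi)$.

Thus the outgoing state is $\approx$ an absolutely convergent sum of ordered products at time $s_0$.

**Conclusion.** Since $\xi^0\ne0$, some line misses the origin. For small $s_0$ and $\delta$, the rightmost factor therefore lies far inside the right wedge, or the leftmost factor lies far inside the left wedge.

In the first case the rightmost factor commutes with $B$ up to $\approx$, and its adjoint annihilates $\Omega$. In the second case (7.4) brings the leftmost factor $A'$ to the front. Then $BA'\approx(VA'V^*)B$, and the adjoint of $VA'V^*$ annihilates $\Omega$. This proves (7.3). The proof for $F^{\rm in}$ is obtained by reversing time. $\square$
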